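# Learning Halfspaces from Label Proportions: Sharp Approximation Thresholds and a Barrier at Bags of Four

Claude

*Autonomous unpublished manuscript*

## Abstract

Outcomes are often released as group totals. A learner then sees bags of examples and the number of positives in each, but not which examples are positive. Suppose that some halfspace reproduces every count. What fraction of the counts can be reproduced by a halfspace found in polynomial time? We show that the answer is exactly $2/5$ for bags of size at most two and exactly $2/9$ for bags of size at most three. The previously known ranges were $[2/5,4/9]$ and $[1/12,1/3]$. From size four onward no constant fraction is attainable: it is NP-hard to match even an $m^{-\delta}$ fraction of $m$ bags, for an absolute constant $\delta>0$. The same reduction gives a polynomially small hardness gap for learning halfspaces with noise.

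## 1 Introduction

Individual outcomes may be confidential or costly to measure while their totals are freely available. In *learning from label proportions*, examples are grouped into bags and only the number of positive labels in each bag is reported. The analyst still wants a rule that classifies individuals. A natural approach is to look for a linear rule whose predicted counts agree with the reported ones.

With individual labels, a consistent linear rule can be found by linear programming whenever one exists. Saket (2021, 2022) showed that aggregation changes this. Even if some halfspace matches every bag, it is NP-hard to match more than about $4/9$ of the bags when they have size at most two, or about $1/q$ when they have size at most $q$. He also gave algorithms that match $2/5$ of the bags for $q=2$ and $1/12$ for $q=3$.

These results leave two questions open. What are the correct constants for bags of two and three? And is a constant fraction attainable for every fixed bag size?

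We answer both. For $q=2$, we prove that Saket's algorithm is optimal. For $q=3$, we raise the guarantee to $2/9$ and prove that this is optimal. For $q\ge4$, we prove that the attainable fraction tends to zero at a polynomial rate in the number of bags. This holds even if each bag has exactly one positive example.

Our algorithm replaces the unobserved indicators of which examples share a label by fractional ones, constrained by the known count. Our strongest lower bound rests on the observation that a bag of four can assert that one of two linear equations holds without saying which.

Section 2 describes the setting and states the theorems. Section 3 explains informally why bag size matters, and Section 4 reviews earlier work. Section 5 develops the methods, Section 6 derives the theorems from them, and Section 7 concludes. The longer proofs are in the Supplementary Material.

## 2 Fitting a Halfspace to Label Counts

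### 2.1 Setting

A *halfspace* is a function $h(x)=\mathbf 1\{\langle w,x\rangle+b>0\}$ on $\mathbb R^d$. An instance is a list of $m$ bags, with repetitions allowed. Each bag $B$ consists of at most $q$ points of $\mathbb Q^d$ and comes with a count $k_B$. The dimension $d$ is part of the input, and $q$ is fixed.

The halfspace $h$ *satisfies* $B$ if $\sum_{x\in B}h(x)=k_B$. An instance is *satisfiable* if one halfspace satisfies all its bags. We call a bag *pure* if $k_B\in\{0,|B|\}$ and *mixed* otherwise.

### 2.2 The Thresholds

For $q\in\{2,3\}$, let $\alpha_q=2/(2^q+1)$. Thus $\alpha_2=2/5$ and $\alpha_3=2/9$.

**Theorem 1.** *Let $q\in\{2,3\}$. Given a satisfiable instance with bags of size at most $q$, a randomized polynomial-time algorithm finds, with high probability, a halfspace that satisfies at least $\alpha_q m$ bags.*

The case $q=2$ is due to Saket (2021). We include it because one argument covers both cases.

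**Theorem 2.** *Let $q\in\{2,3\}$ and $\varepsilon>0$. For bags of size exactly $q$, it is NP-hard to distinguish satisfiable instances from instances in which every halfspace satisfies at most $(\alpha_q+\varepsilon)m$ bags.*

**Theorem 3.** *There is a constant $\delta>0$ with the following property for every $q\ge4$. For bags of size exactly $q$ and count one, it is NP-hard to distinguish satisfiable instances from instances in which every halfspace satisfies at most $m^{1-\delta}$ bags.*

All reductions are deterministic and run in polynomial time. Table 1 compares the theorems with what was known.

| Bag size | Earlier algorithm | Earlier hardness | This paper |
|---|---|---|---|
| $q=2$ | $2/5$ | $4/9+\varepsilon$ | threshold $2/5$ |
| $q=3$ | $1/12$ | $1/3+\varepsilon$ | threshold $2/9$ |
| $q\ge4$ | no constant known | $1/q+\varepsilon$ | hardness $m^{-\delta}$ |

*Table 1: Fraction of the bags of a satisfiable instance that can be satisfied efficiently by a halfspace. Earlier results are from Saket (2021, 2022).*

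## 3 Why Bag Size Matters

This section describes informally the two mechanisms behind the theorems.

### 3.1 Bags of Two or Three: A Trade-off

Pure bags reveal their labels, so linear programming satisfies all of them. It may satisfy no mixed bag. Alternatively, a suitable random halfspace satisfies each pure bag with probability at least $2^{-q}$ and each mixed bag with probability at least $2^{1-q}$.

If a fraction $p$ of the bags is pure, the two strategies achieve $p$ and $2^{-q}(2-p)$. These coincide at $p=\alpha_q$:

$$\alpha_q2^{-q}+(1-\alpha_q)2^{1-q}=\alpha_q. \tag{1}$$

One might hope to do better by tilting the random halfspace toward the known labels. Our hard instances prevent this by making mixed bags far more sensitive to a tilt than pure bags. Any tilt large enough to help the pure bags has already destroyed the mixed ones.

### 3.2 Bags of Four: A Choice Between Equations

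Two nearly identical points receive different labels only if the boundary of the halfspace passes between them. Separating them therefore amounts to solving a linear equation in $(w,b)$ to high precision.

Now form a bag from two such pairs and report a count of one. The learner must separate one of the pairs, and is not told which. Theorem 3 thus reduces to a question about pairs of linear equations in which one equation of each pair holds.

## 4 Learning from Label Proportions: Background

Estimation from label proportions has a substantial statistical literature (see, e.g., Quadrianto et al., 2009). On the computational side, Fish and Reyzin (2017) prove hardness in a model with a single overall proportion. Brahmbhatt et al. (2023) learn halfspaces efficiently from random bags of Gaussian examples. Guruswami and Saket (2023) treat disjunctions and parities.

The closest work is that of Saket (2021, 2022). Our algorithm follows his plan of taking the better of a linear program and Gaussian rounding of a semidefinite program. His program for bags of three also has auxiliary variables. Our constraint and its analysis (Proposition 1) are different, and they give the sharp constant. For larger bags, he obtains a guarantee of order $1/q$ under a weaker notion of satisfying a bag. Theorem 3 shows that some such weakening is necessary.

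Our proof of Theorem 2 uses the framework of Guruswami et al. (2016), in which the constraints of Smooth Label Cover define a linear subspace. Proposition 2 adapts the decoding argument of Briët et al. (2017) so that it needs no normalization across vertices. Building mixed bags from disjoint random sets, and choosing a scale at random, are devices found in Guruswami and Saket (2023). The new element is the test in Section 5.4, with its two widely separated densities.

Theorem 3 builds on work about inconsistent linear systems. The encoding of Label Cover by linear equations goes back to Arora et al. (1997). Combining equations with generic coefficients, and representing an equation by two nearby examples, are used by Feldman et al. (2009) and Guruswami and Raghavendra (2009). Our addition is the step in Appendix C that turns an inverse polylogarithmic error into an inverse polynomial one at polynomial cost.

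Polynomial gaps were recently obtained for codes and lattices through moment constraints over finite fields (see Hair and Sahai, 2026, and the account of Song's reduction in Gao, 2026). Our unknowns are real, and we do not use those constructions.

## 5 Methodology

### 5.1 Intuition

In a mixed bag of three, exactly one pair of points shares a label. We do not know which pair, but each point has at most one such partner. The algorithm lets each point divide this allowance between the other two. That is enough to keep the three points apart under random rounding.

The lower bounds proceed in two steps. First, we confine the learner's coefficients to a subspace in which valid solutions are concentrated on few coordinates and invalid ones are spread out. Second, we construct bags that only concentrated vectors satisfy well.

### 5.2 Notation and Preliminaries

We write $[n]=\{1,\dots,n\}$, $\|\cdot\|$ for the Euclidean norm, $e_i$ for a standard basis vector, and $\mathbf 1$ for the all-ones vector. A linear form is identified with its vector of coefficients. A *reduction* is a deterministic polynomial-time map from instances of an NP-complete problem, which we call YES or NO instances.

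We use the following published results.

**Fact 1** (Smooth Label Cover; Guruswami et al., 2016, in the form stated by Briët et al., 2017). *For all $\zeta,\gamma>0$ there are integers $L$, $L'$ and $D$, with $D$ depending only on $\zeta$, and a reduction that produces a regular graph $(V,E)$ with maps $\pi_{ev}:[L]\to[L']$ for $v\in e\in E$. A labeling $\ell:V\to[L]$ satisfies $e=uv$ if $\pi_{eu}(\ell(u))=\pi_{ev}(\ell(v))$. In the YES case some labeling satisfies all edges. In the NO case every labeling satisfies less than a $\zeta$ fraction. Moreover:*

- *for each $v$ and $i\neq j$, at most a $\gamma$ fraction of the edges at $v$ have $\pi_{ev}(i)=\pi_{ev}(j)$;*
- *each fiber of each $\pi_{ev}$ has at most $D$ elements;*
- *any $\beta|V|$ vertices span at least $\beta^2|E|/2$ edges.*

**Fact 2** (Label Cover; Dinur and Steurer, 2014, building on Moshkovitz and Raz, 2010). *For each $c>0$ there is a reduction that produces a bipartite multigraph $(U,V,E)$ with at most $n$ edges and partial maps $\pi_e:[n]\to[n]$. A labeling satisfies $e=(u,v)$ if $\pi_e(\ell(u))=\ell(v)$. In the YES case some labeling satisfies all edges. In the NO case every labeling satisfies at most a $(\log n)^{-c}$ fraction.*

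Dinur and Steurer allow edge weights. Replacing an edge of normalized weight $p_e$ by $\lfloor 2|E|p_e\rfloor$ copies at most doubles the value, so we may omit them.

**Fact 3** (Berry–Esseen). *Let $\|r\|=1$, and let $\xi$ have independent Bernoulli$(\rho)$ coordinates. The distribution function of $\langle r,\xi\rangle$ differs by at most $\|r\|_\infty/\sqrt{\rho(1-\rho)}$ from the normal one with the same mean and variance.*

**Fact 4** (Derandomization). *The following objects can be constructed in time polynomial in their size.*

- *(a) For $K\le n$, a family of $O(n^2)$ maps $[n]\to[K]$ under which any two distinct inputs collide with probability at most $1/K$ (Carter and Wegman, 1979).*
- *(b) On any vertex set, a regular multigraph of degree $t^{O(1)}$ in which a $k$-step random walk from a uniform vertex stays inside any given set of density $\beta$ with probability at most $(\beta+1/t)^k$ (Ajtai et al., 1987; see Hoory et al., 2006).*
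- *(c) For a fixed power of two $s$, a family of $\mathrm{poly}(|Y|,2^t)$ colorings $Y\to[s]$ under which the colors of any $t$ distinct elements are within $2^{-t}$ of uniform in total variation (Naor and Naor, 1993).*

### 5.3 An Optimization Problem

Append a coordinate equal to one to every point, and write $\tilde x=(x,1)$. If the instance is satisfiable, then after a small shift and a rescaling it is satisfied by a vector $w^*$ with $|\langle w^*,\tilde x\rangle|\ge1$ at every point.

We look for a positive semidefinite matrix $\Sigma$ that plays the role of $w^*w^{*\top}$. For points $x_i,x_j$ of one bag, write $G_{ij}=\tilde x_i^\top\Sigma\tilde x_j$. We require

$$G_{ii}\ge1,\qquad G_{ij}\ge0\ \text{ in pure bags},\qquad G_{12}\le0\ \text{ in mixed bags of two}. \tag{2}$$

Each mixed bag of three receives six variables $f_{ij}\ge0$, $i\ne j$. For $\{i,j,k\}=\{1,2,3\}$ we require

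$$f_{ij}+f_{ik}\le G_{ii},\qquad G_{ij}\le\sqrt{f_{ij}f_{ji}}. \tag{3}$$

The ratio $f_{ij}/G_{ii}$ relaxes the indicator that $x_i$ and $x_j$ share a label.

These constraints form a semidefinite program, and $\Sigma=w^*w^{*\top}$ is feasible. To check (3), set $f_{ij}=G_{ii}$ and $f_{ji}=G_{jj}$ for the pair that shares a label, and set the other four variables to zero.

Define $\theta_{ij}\in[0,\pi]$ by $\cos\theta_{ij}=G_{ij}/\sqrt{G_{ii}G_{jj}}$.

**Proposition 1.** *Constraint (3) implies $\theta_{12}+\theta_{13}+\theta_{23}\ge\pi$.*

*Proof.* Suppose not. Then there is a triangle with sides $\ell_1,\ell_2,\ell_3>0$ in which the angle $\phi_{ij}$ between sides $i$ and $j$ exceeds $\theta_{ij}$ for every pair. Adding the three laws of cosines gives the equality below:

$$\sum_i\ell_i^2=2\sum_{i<j}\ell_i\ell_j\cos\phi_{ij}<2\sum_{i<j}\ell_i\ell_j\cos\theta_{ij}\le\sum_{i<j}\Big(\ell_i^2\frac{f_{ij}}{G_{ii}}+\ell_j^2\frac{f_{ji}}{G_{jj}}\Big)\le\sum_i\ell_i^2 .$$

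The last two steps use (3) and the inequality of arithmetic and geometric means. This is a contradiction. ∎

### 5.4 A Test for Small Bags

We call a vector $r$ *$\eta$-spread* if $\|r\|_\infty\le\eta\|r\|$. The zero vector counts as spread.

**Proposition 2.** *For every $\eta\in(0,1)$ there are an integer $L$ and a reduction that produces a rational subspace $H\subseteq(\mathbb R^L)^V$ such that:*

- *(a) In the YES case, some $r\in H$ has a standard basis vector in every block $r_v$.*
- *(b) In the NO case, for every $r\in H$, all but at most an $\eta$ fraction of the blocks are $\eta$-spread.*

The proof is in Appendix A.

We now design bags in $\mathbb R^L$ that distinguish the two kinds of block. Fix $q\in\{2,3\}$ and a large integer $N$, and set

$$\rho=1/N,\qquad \eta=N^{-8},\qquad \kappa=\eta/L .$$

The test outputs a pure bag with probability $\alpha_q$ and a mixed bag otherwise.

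**Pure bag.** Draw $\xi^1,\dots,\xi^q$ with independent Bernoulli$(\eta)$ coordinates. The points are $(\xi^j+j\kappa\mathbf 1)/\eta$ for $j\in[q]$. The count is $q$.

**Mixed bag.** Draw $\xi,\xi'$ with independent Bernoulli$(\rho)$ coordinates, and draw $\lambda$ uniformly from $[N]$. Put $x_i=\xi_i(1-\xi_i')$ and $y_i=\xi_i'(1-\xi_i)$. The bag consists of the first $q$ of the points

$$\lambda\big(x+2\kappa(\mathbf 1-2y)\big),\qquad \lambda(y-\kappa\mathbf 1),\qquad \lambda(y+\kappa\mathbf 1).$$

The count is $q-1$.

**Proposition 3.** *The test has the following properties.*

- *(a) For each $i$, the halfspace with coefficients $e_i$ and offset zero satisfies every bag that the test can output.*
- *(b) A halfspace with $\eta$-spread coefficients and any offset satisfies the random bag with probability at most $\alpha_q+O(N^{-1/4})$. The implied constant is absolute.*

The proof is in Appendix B.

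### 5.5 Reduction to Groups of Equations

Larger bags call for a hardness statement about linear equations. It must tolerate both a small error and the offset of the halfspace.

**Proposition 4.** *Let $s\ge2$ be a power of two. There are a constant $\delta_s>0$ and a reduction that produces a rational number $\nu\in(0,1/2)$, a rational linear form $\mu$ on $\mathbb R^d$, and $m$ groups of $s$ rational linear forms each, such that:*

- *(a) In the YES case, there is a $w$ with $\mu(w)=1$ at which, in every group, $s-1$ forms vanish and the remaining form is at least $1$.*
- *(b) In the NO case, for every $w$ with $\mu(w)\ne0$ and every real $b$, at most an $m^{-\delta_s}$ fraction of the $sm$ forms $a$ satisfy*

$$|a(w)+b|\le\nu|\mu(w)|. \tag{4}$$

*The number $m$ tends to infinity with the size of the input.*

The proof is in Appendix C.

## 6 Results

### 6.1 Results for Bags of Two and Three

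**Proof of Theorem 1.** Let $p$ be the fraction of pure bags. If $p\ge\alpha_q$, we satisfy all of them by linear programming. Otherwise, we solve (2)–(3), draw $g\sim\mathcal N(0,\Sigma)$, and label $x$ by $\mathbf 1\{\langle g,\tilde x\rangle>0\}$.

Two points receive different labels with probability $\theta_{ij}/\pi$ (Goemans and Williamson, 1995). A non-constant labeling of three points separates exactly two pairs. It therefore occurs with probability $(\theta_{12}+\theta_{13}+\theta_{23})/(2\pi)$. Since $g$ and $-g$ have the same law, the counts $k$ and $|B|-k$ are equally likely. These facts give the following bounds.

| Bag | Angles | Probability of being satisfied |
|---|---|---|
| one point | | $1/2$ |
| pure, two points | $\theta_{12}\le\pi/2$ | $\ge1/4$ |
| mixed, two points | $\theta_{12}\ge\pi/2$ | $\ge1/2$ |
| pure, three points | sum $\le3\pi/2$ | $\ge1/8$ |
| mixed, three points | sum $\ge\pi$ (Proposition 1) | $\ge1/4$ |

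The expected number of satisfied bags is thus at least $2^{-q}(2-p)m$. Because $pm$ is an integer below $\alpha_qm$, we have $pm\le\alpha_qm-1/9$. By (1), the expectation is at least $\alpha_qm+1/72$.

Appendix D shows that finite precision reduces this expectation by at most $1/144$. One draw then satisfies at least $\alpha_qm$ bags with probability at least $1/(144m)$. We repeat polynomially many times and keep the best halfspace. ∎

**Proof of Theorem 2.** Choose $N$ large and apply Proposition 2 with $\eta=N^{-8}$. Compute a rational basis of $H$, so that its elements are the vectors with blocks $r_v=Q_vw$ for $w\in\mathbb R^d$.

For each $v\in V$, list the bags of the test with multiplicities proportional to their probabilities, and replace each point $x$ by $Q_v^\top x$. The test has constantly many outcomes, all with rational probabilities, so this takes polynomial time. On the bags of $v$, the halfspace $(w,b)$ acts as the halfspace $(r_v,b)$ acts on the test.

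In the YES case, Propositions 2(a) and 3(a) show that the instance is satisfiable. In the NO case, Propositions 2(b) and 3(b) bound the satisfied fraction by $\eta+\alpha_q+O(N^{-1/4})$. This is at most $\alpha_q+\varepsilon$ for large $N$. ∎

### 6.2 Results for Bags of Four or More

**Proof of Theorem 3.** Apply Proposition 4 with $s=2$, and put $\kappa=\nu/q$. Each group $(a,a')$ gives one bag with count one, made of the two clusters

$$\{-a+j\kappa\mu:\ j=1,-1\}\quad\text{and}\quad\{-a'+j\kappa\mu:\ j=1,-1,-2,\dots,-(q-3)\}.$$

The clusters have sizes $2$ and $q-2\ge2$.

In the YES case, take the vector $w$ of Proposition 4(a) and offset zero. The cluster whose form vanishes has exactly one positive point. The other cluster has none, because its form is at least $1$. Every bag is satisfied.

In the NO case, suppose that $(w,b)$ satisfies a bag. Each cluster has at least two points, so the cluster containing the positive point also contains a negative one. Call its form $a$. Then $-a(w)+b+j\kappa\mu(w)$ is positive for one $j$ and non-positive for another, with $|j|\le q$ in both cases. This forces $\mu(w)\neq0$ and $|a(w)-b|\le\nu|\mu(w)|$.

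By Proposition 4(b), applied with $-b$, at most $2m^{1-\delta_2}$ forms have this property. For large $m$ the theorem follows with $\delta=\delta_2/2$. ∎

In the YES instances of Theorems 2 and 3, the satisfying linear form takes distinct values on the points of each bag. A repeated point within a bag would therefore reveal a NO instance. The problems thus remain hard if bags are required to be sets.

### 6.3 Results for Noisy Individual Labels

Proposition 4 also applies when labels are observed but some are wrong. Feldman et al. (2009) and Guruswami and Raghavendra (2009) proved that accuracy $1/2+\varepsilon$ is NP-hard to reach when accuracy $1-\varepsilon$ is possible. Feldman et al. also allow $\varepsilon=2^{-\Omega(\sqrt{\log n})}$, assuming that NP has no quasi-polynomial algorithms. For constant noise, we obtain a polynomially small advantage from a polynomial-time reduction.

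**Corollary 1.** *For every $\varepsilon>0$ there is a $\delta>0$ such that, given $M$ labeled examples, it is NP-hard to distinguish whether some halfspace has accuracy at least $1-\varepsilon$ or every halfspace has accuracy at most $1/2+M^{-\delta}$.*

*Proof.* Apply Proposition 4 with $s\ge1/\varepsilon$. For each form $a$, include $a+\nu\mu$ with label one and $a-\nu\mu$ with label zero, so that $M=2sm$.

In the YES case, both examples are classified correctly whenever $a$ vanishes. The accuracy is then at least $1-1/s$. In the NO case, classifying both correctly requires $\mu(w)>0$ and (4). The accuracy is then at most $(1+m^{-\delta_s})/2$. ∎

## 7 Discussion

We have determined, for every fixed bag size, the best constant fraction of label counts that an efficiently computed halfspace can be guaranteed to match. Unless NP has randomized polynomial-time algorithms, it is $1$, $2/5$ and $2/9$ for sizes one, two and three, and zero from size four onward. A constant guarantee for halfspaces on larger bags must therefore rest on further assumptions, such as randomly formed bags, or on a more forgiving objective.

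Our lower bounds have three limitations. They concern a learner who outputs a single halfspace, whereas Saket's weaker bounds also cover functions of constantly many halfspaces. The instances in Theorem 3 and Corollary 1 have polynomial bit length but exponentially small margins. Finally, we have not determined the best exponent $\delta$. Richer hypotheses, margin conditions and the optimal exponent are natural subjects for further work.

---

# SUPPLEMENTARY MATERIAL

## A Proof of Proposition 2

### Step 1: The subspace

Apply Fact 1 with $\zeta=\eta^6/324$. This fixes $D$, and we then choose $\gamma$ so that $\gamma(9D^2/\eta^2)^2\le\eta^2/8$. Let $H$ consist of the vectors $r$ such that

$$\sum_{i:\,\pi_{eu}(i)=j}r_u(i)=\sum_{i:\,\pi_{ev}(i)=j}r_v(i)\qquad\text{for all }e=uv\in E,\ j\in[L']. \tag{5}$$

If $\ell$ satisfies every edge, the blocks $r_v=e_{\ell(v)}$ obey (5). This proves (a).

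### Step 2: Edges without collisions

Let $r\in H$, and let $P$ be the set of vertices whose blocks are not $\eta$-spread. Suppose that $|P|\ge\eta|V|$. For $v\in P$ the block $r_v$ is nonzero, and we define

$$A_v=\Big\{i:|r_v(i)|\ge\frac{\eta\|r_v\|}{3}\Big\},\qquad A_v'=\Big\{i:|r_v(i)|\ge\frac{\eta\|r_v\|}{3D}\Big\}.$$

Then $1\le|A_v|\le9/\eta^2$ and $|A'_v|\le9D^2/\eta^2$.

By the choice of $\gamma$, the map $\pi_{ev}$ fails to be injective on $A_v'$ for at most an $\eta^2/8$ fraction of the edges at $v$. In total this excludes at most $\eta^2|E|/4$ edges. Since $P$ spans at least $\eta^2|E|/2$ edges, at least $\eta^2|E|/4$ edges inside $P$ are injective at both ends.

### Step 3: Decoding

Take such an edge $e=uv$, named so that $\|r_u\|\ge\|r_v\|$. Choose $i$ with $|r_u(i)|>\eta\|r_u\|$, and let $j=\pi_{eu}(i)$. The other members of the fiber of $j$ at $u$ lie outside $A_u'$. They contribute at most $\eta\|r_u\|/3$ in absolute value. Both sides of (5) therefore have absolute value above $2\eta\|r_u\|/3\ge2\eta\|r_v\|/3$.

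In the fiber of $j$ at $v$, the members outside $A_v'$ contribute at most $\eta\|r_v\|/3$, and at most one member lies in $A_v'$. That member must exist and belong to $A_v$. Hence some pair of labels in $A_u\times A_v$ satisfies $e$.

Label each $v\in P$ independently and uniformly from $A_v$. The expected fraction of satisfied edges is at least $(\eta^2/4)(\eta^2/9)^2=\zeta$. This is impossible in the NO case, which proves (b). ∎

## B Proof of Proposition 3

### Step 1: Basis vectors

All coordinates of the points in a pure bag are positive. In a mixed bag, the $i$th coordinates of the three listed points have signs $(-,+,+)$ if $y_i=1$ and $(+,-,+)$ if $y_i=0$. In either case, exactly $q-1$ of the first $q$ are positive. This proves (a).

For (b), let $(r,b)$ be the halfspace. If $r=0$, all points receive the same label. No mixed bag is then satisfied, and the bound holds. Otherwise, rescale $(r,b)$ so that $\|r\|=1$ and $\|r\|_\infty\le\eta$, and put $S=\langle r,\mathbf 1\rangle$.

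Before the scaling by $\lambda$ or $1/\eta$, the terms involving $\kappa$ change any inner product with $r$ by at most $3\kappa\|r\|_1\le3\eta$.

### Step 2: Mixed bags

Condition on $\lambda$, and let $\xi\xi'$ denote the coordinatewise product. Define

$$X=\langle r,\xi\rangle-\rho^2S+b/\lambda,\qquad X'=\langle r,\xi'\rangle-\rho^2S+b/\lambda,\qquad Z=\rho^2S-\langle r,\xi\xi'\rangle .$$

The variables $X$ and $X'$ are independent and identically distributed. Their variance is $\rho(1-\rho)$ and their mean is

$$c_\lambda=\rho(1-\rho)S+b/\lambda .$$

The variable $Z$ has mean zero and variance at most $\rho^2$.

After division by $\lambda$, the affine function $\langle r,\cdot\rangle+b$ equals $X+Z$ at the first point and $X'+Z$ at the others, up to errors of at most $3\eta\le\rho^{3/4}$. Chebyshev's inequality gives $\Pr(|Z|>\rho^{3/4})\le\rho^{1/2}$. Fact 3 gives $\Pr(|X|\le2\rho^{3/4})=O(\rho^{1/4})$, and the same holds for $X'$.

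Outside an event of probability $O(\rho^{1/4})$, the first point therefore has label $\mathbf 1\{X>0\}$ and the others have label $\mathbf 1\{X'>0\}$. For $q=2$, the bag is then satisfied when these two labels differ. For $q=3$, it is satisfied when $X\le0<X'$. Writing $\beta=\Pr(X>0)$, we obtain

$$\Pr(\text{mixed bag satisfied}\mid\lambda)\le2^{3-q}\beta(1-\beta)+O(\rho^{1/4}). \tag{6}$$

This is always at most $2^{1-q}+O(\rho^{1/4})$. If $|c_\lambda|\ge1$, Chebyshev's inequality gives $\beta(1-\beta)\le\rho$, and (6) is $O(\rho^{1/4})$.

### Step 3: Two cases

**Case 1: $|c_\lambda|<1$ for at most one $\lambda\in[N]$.** A mixed bag is satisfied with probability at most $1/N+O(\rho^{1/4})$. Even if every pure bag is satisfied, the total is at most $\alpha_q+O(N^{-1/4})$.

**Case 2: $|c_\lambda|<1$ for two values of $\lambda$.** Their reciprocals differ by at least $N^{-2}$, so $|b|\le2N^2$. It follows that $\rho(1-\rho)|S|\le3N^2$, and hence $|S|\le6N^3$.

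The $j$th point of a pure bag is positive exactly when $\langle r,\xi^j\rangle+j\kappa S+\eta b>0$. This variable has variance $\eta(1-\eta)$ and a mean of absolute value $O(\eta N^3)$. By Fact 3, it is positive with probability at most

$$\tfrac12+O(\sqrt\eta\,N^3)=\tfrac12+O(1/N).$$

The $q$ points are independent, so a pure bag is satisfied with probability at most $2^{-q}+O(1/N)$. Combining this with (6) and (1) gives a total of at most $\alpha_q+O(N^{-1/4})$. ∎

## C Proof of Proposition 4

Start from Fact 2 with $c=3$, and put $t=\lceil\log_2n\rceil$. We may assume that $n$ is large. In the NO case, every labeling then satisfies at most a $t^{-2}$ fraction of the edges.

### Step 1: Walks and cells

Let $K=t^3$, and let $\mathcal F$ be the family of maps $[n]\to[K]$ from Fact 4(a). A *node* is a pair $(e,f)\in E\times\mathcal F$. Place the graph of Fact 4(b) on the nodes.

Let $R=1+\lceil2t/\log_2t\rceil$, and consider all walks

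$$\omega=\big((e_1,f_1),\dots,(e_R,f_R)\big)$$

of $R-1$ steps, counted with multiplicity. Write $u_j$ for the endpoint of $e_j$ in $U$. A *cell* is an element of $Y=[K]^R$. Since $t^{O(R)}=2^{O(t)}$, there are polynomially many walks and cells.

### Step 2: The subspace

We use three kinds of real variables:

- a single variable $\mu$;
- a variable $r_v(i)$ for each vertex $v\in U\cup V$ and label $i\in[n]$;
- a variable $z_\omega(j,i,y)$ for each walk $\omega$, position $j\in[R]$, label $i\in[n]$ and cell $y$ with $y_j=f_j(i)$.

We impose the homogeneous equations

$$\sum_i r_v(i)=\mu\qquad(v\in V), \tag{7}$$

$$r_v(k)=\sum_{i:\,\pi_e(i)=k}r_u(i)\qquad(e=(u,v)\in E,\ k\in[n]), \tag{8}$$

$$r_{u_j}(i)=\sum_{y:\,y_j=f_j(i)}z_\omega(j,i,y)\qquad(\text{all }\omega,j,i). \tag{9}$$

Parametrize the solution space by $w\in\mathbb R^d$ using a rational basis. Every variable, including $\mu$, becomes a linear form in $w$.

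### Step 3: The groups of forms

Each walk has $W=RnK^{R-1}$ variables $z_\omega(j,i,y)$. Number them by $\iota(j,i,y)\in[W]$.

We create one group for each walk $\omega$, each coloring $\chi:Y\to[s]$ from Fact 4(c), and each integer $\sigma\in[nW]$. Its forms are

$$a_c=\sum_{(j,i,y):\ \chi(y)=c}\sigma^{\iota(j,i,y)}\,z_\omega(j,i,y),\qquad c\in[s].$$

Finally, set

$$\theta=n^{-2}K^{-R},\qquad \nu=\frac{\theta}{2(W+1)(nW+1)^W}.$$

The number of groups satisfies $n\le m\le n^{C}$ for a constant $C=C(s)$. All numbers have polynomial bit length, and the construction takes polynomial time.

### Step 4: The YES case

Let $\ell$ satisfy every edge. Set $\mu=1$ and $r_v=e_{\ell(v)}$ for all vertices. For each walk, define the cell

$$y^*=\big(f_1(\ell(u_1)),\dots,f_R(\ell(u_R))\big).$$

Set $z_\omega(j,\ell(u_j),y^*)=1$ for every $j$, and set the other variables of the walk to zero. Equations (7)–(9) hold.

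All nonzero variables of the walk belong to the single cell $y^*$. Thus $a_c=0$ for $c\ne\chi(y^*)$. The remaining form is a nonempty sum of powers of $\sigma$, so it is at least $1$. This proves (a).

### Step 5: In the NO case, most edges see many heavy labels

Fix $w$ with $\mu(w)\neq0$ and a real number $b$. Dividing both by $\mu(w)$ preserves (4), so assume that $\mu(w)=1$.

Call a label $i$ *heavy* at $u\in U$ if $|r_u(i)|\ge n^{-2}$. Call $u$ *thin* if it has fewer than $t$ heavy labels.

By (7), each $v\in V$ has a label $\ell(v)$ with $|r_v(\ell(v))|\ge1/n$. By (8), for every edge $e=(u,v)$, some heavy label at $u$ is mapped to $\ell(v)$ by $\pi_e$.

Give each non-isolated $u$ a uniformly random heavy label. Every edge with a thin endpoint is then satisfied with probability at least $1/t$. Such edges therefore make up at most a fraction $t\cdot t^{-2}=1/t$ of $E$.

### Step 6: Almost all walks occupy many cells

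For each $u$ that is not thin, fix $t$ of its heavy labels. Call a node $((u,v),f)$ *good* if $u$ is not thin and $f$ is injective on these $t$ labels. The fraction of nodes that are not good is at most $1/t+t^2/K=2/t$.

By Fact 4(b), the fraction of walks with no good node is at most

$$(3/t)^{R-1}\le t^{-(R-1)/2}\le2^{-t}\le1/n .$$

Say that a cell $y$ is *occupied* for $\omega$ if $|z_\omega(j,i,y)|\ge\theta$ for some $j$ and $i$. Suppose that $\omega$ has a good node at position $j$. By (9), each of the $t$ fixed heavy labels $i$ at $u_j$ gives an occupied cell with $y_j=f_j(i)$. These cells have distinct $j$th coordinates. Hence $\omega$ has at least $t$ occupied cells.

### Step 7: Almost all forms violate (4)

Fix a walk with $t$ occupied cells and a color $c$. By Fact 4(c), the fraction of colorings that give none of these cells the color $c$ is at most

$$(1-1/s)^t+2^{-t}\le n^{-1/s}+1/n .$$

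Fix any other coloring. As a function of $\sigma$, the quantity $P(\sigma)=a_c(w)+b$ is a polynomial of degree at most $W$. One of its non-constant coefficients has absolute value at least $\theta$.

Suppose that $|P(\sigma)|\le\nu$ at $W+1$ distinct integers in $[nW]$. Each Lagrange basis polynomial for these points is a product of $W$ factors $(\sigma-\sigma_l)/(\sigma_k-\sigma_l)$ whose denominators are nonzero integers. Its coefficients are therefore at most $(nW+1)^W$ in absolute value. Every coefficient of $P$ is then at most $(W+1)(nW+1)^W\nu=\theta/2$ in absolute value, which is a contradiction. So (4) holds for at most $W$ values of $\sigma$, which is a $1/n$ fraction of them.

Adding the exceptional walks, colorings and values of $\sigma$, the fraction of forms that satisfy (4) is at most $n^{-1/s}+3/n$. For large $n$, this is at most $m^{-\delta_s}$ with $\delta_s=1/(2sC)$. This proves (b). ∎

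## D Numerical Precision in Theorem 1

Given the true labels, the conditions on $w^*$ in Section 5.3 form a rational linear system. We may therefore take $\|w^*\|\le\Lambda=2^{\mathrm{poly}}$, where poly denotes a polynomial in the input length.

Add the constraint $\operatorname{tr}\Sigma\le2\Lambda^2$, and weaken $G_{ii}\ge1$ to $G_{ii}\ge1/2$. Allow an additive slack $\tau$ in each bound on an off-diagonal entry $G_{ij}$ in (2)–(3). Here $\tau$ is a small constant multiple of $m^{-2}$.

The resulting convex set is bounded and contains a ball of radius $2^{-\mathrm{poly}}$. For its center, take $\Sigma=w^*w^{*\top}+\upsilon I$ and $f_{ij}=(1-2\upsilon)f^*_{ij}+\upsilon/2$, where $f^*$ is the feasible choice of Section 5.3 and $\upsilon=2^{-\mathrm{poly}}$ is sufficiently small. The ellipsoid method therefore finds a rational point of the set in polynomial time (Grötschel et al., 1988).

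At this point, every required bound on $\cos\theta_{ij}$ holds up to an additive $2\tau$. Changing a cosine by $2\tau$ changes the angle by $O(\sqrt\tau)$. The proof of Proposition 1 uses only the bounds on the cosines and the constraints $f_{ij}+f_{ik}\le G_{ii}$. It therefore applies to the angles whose cosines are $\max\{\cos\theta_{ij}-2\tau,-1\}$. Each probability in Section 6.1 thus falls by at most $O(\sqrt\tau)$.

Finally, every $\langle g,\tilde x\rangle$ has variance at least $1/2$. Generating $g$ to polynomially many bits therefore changes some label only with exponentially small probability. With a small enough constant in the choice of $\tau$, the two errors together reduce the expected number of satisfied bags by at most $1/144$. ∎
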